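\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\m}{\mathbf m}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\RN}{\mathbb R^N}
\newcommand{\NN}{\mathbf N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\EE}{\mathbb E}
\newcommand{\kV}{k^{\{V\}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Gr}{\|V\|_{\rm Gr}}
\newcommand{\Dr}{\|V\|_{\rm dr}}

\begin{document}

\title[Dunkl Schr\"odinger semigroups]{On sharp heat kernel bounds\\ for Dunkl Schr\"odinger semigroups}
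\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h_t(\x,\y)$ be the Dunkl heat kernel of an arbitrary root system in $\RN$, and let $\kV_t(\x,\y)$ be the heat kernel of $-\Delta_k+V$. Dziuba\'nski and Hejna proved for $V\ge0$ that $h_{ct}\le C\kV_t$ with some $c>0$ exactly when $V$ is Green bounded. We show that every $c<1$ is then admissible, and that $\kV_t/h_t$ is bounded below by a power of $2+d(\x,\y)^2/t$, where $d$ is the orbit distance. The endpoint $c=1$ holds if and only if
$$\sup_{\x,\xi\in\RN}\int_0^\infty\int_{\RN}\frac{e^{-\|\x+s\xi-\z\|^2/s}}{w(B(\x+s\xi,\sqrt s))}\,V(\z)\,dw(\z)\,ds<\infty,$$
and we list the systems for which this is equivalent to Green boundedness. We also characterize the comparability of $\kV_t$ and $h_t$ for $V\le0$. The proofs rest on optimal two-sided bounds for the Dunkl kernel, which we obtain for all root systems. They confirm a conjecture of Graczyk and Sawyer.
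\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The heat kernel of $-\Delta+V$ on $\RN$, where $N\ge3$ and $V\ge0$, may satisfy two kinds of Gaussian lower bounds. A bound with some constant in the exponent holds precisely when the Newtonian potential of $V$ is bounded (see \cite{Sem}). A bound by a multiple of the Gauss--Weierstrass kernel itself is governed by an anisotropic condition, which is the same as the previous one for $N=3$ and strictly stronger for $N\ge4$ (see \cite{Zhang,MS,BDS}). This paper is about bounds of the second kind in the Dunkl setting.

Let $R\subset\RN$ be a normalized root system with reflection group $G$ and multiplicity function $k>0$. Put
$$dw(\x)=\prod_{\alpha\in R}|\ip\x\alpha|^{k(\alpha)}\,d\x,\qquad \NN=N+\sum_{\alpha\in R}k(\alpha),\qquad d(\x,\y)=\min_{g\in G}\|\x-g\y\|.$$
The classical case $R=\emptyset$ is allowed, and multiplicities $k\ge0$ are covered by deleting the roots on which $k$ vanishes. We write $h_t(\x,\y)$ for the heat kernel of the Dunkl Laplacian $\Delta_k$ and $\kV_t(\x,\y)$ for that of $L=-\Delta_k+V$ (see Sections \ref{sec:prel} and \ref{sec:bridge}). Unless stated otherwise, inequalities between kernels are meant for all $\x,\y\in\RN$ and $t>0$.

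For a measurable function $V$ let
$$\cG_s(\x,\z)=\frac{e^{-d(\x,\z)^2/s}}{w(B(\x,\sqrt s))},\qquad \cG_sV(\x)=\int_{\RN}\cG_s(\x,\z)|V(\z)|\,dw(\z),$$
$$\Gr=\sup_{\x\in\RN}\int_0^\infty\cG_sV(\x)\,ds,\qquad \Dr=\sup_{\x,\xi\in\RN}\int_0^\infty\cG_sV(\x+s\xi)\,ds.$$
We call $V$ \emph{Green bounded} if $\Gr<\infty$, and \emph{Green bounded with drift} if $\Dr<\infty$. Neither notion changes when $d$ is replaced by the Euclidean distance, because
\begin{equation}\label{eq:dsum}
e^{-\|\x-\z\|^2/s}\le e^{-d(\x,\z)^2/s}\le\sum_{g\in G}e^{-\|g\x-\z\|^2/s}.
\end{equation}
We assume that $\NN>2$, since otherwise only $V=0$ is Green bounded.

Dziuba\'nski and Hejna \cite[Theorem 1.1]{DH} proved the equivalence of (a) and (d) below. Their constant $c$ is not specified and depends on $V$. Our first result removes this loss in the Gaussian exponent.

\begin{theorem}\label{teo:green}
For $0\le V\in L^1_{\rm loc}(dw)$ the following are equivalent.
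\begin{enumerate}[(a)]
\item There are $c,C>0$ such that $h_{ct}(\x,\y)\le C\kV_t(\x,\y)$.
\item For every $c\in(0,1)$ there is $C>0$ such that $h_{ct}(\x,\y)\le C\kV_t(\x,\y)$.
\item There is $M\ge0$ such that $\kV_t(\x,\y)\ge\big(2+d(\x,\y)^2/t\big)^{-M}h_t(\x,\y)$.
\item $V$ is Green bounded.
\end{enumerate}
In {\rm(c)} one may take $M=C\Gr$ with $C$ independent of $V$.
\end{theorem}

No $c>1$ is admissible, even for $V=0$. The next two theorems settle the endpoint $c=1$.

\begin{theorem}\label{teo:drift}
Let $0\le V\in L^1_{\rm loc}(dw)$. There is $C>0$ such that $h_t(\x,\y)\le C\kV_t(\x,\y)$ if and only if $V$ is Green bounded with drift.
\end{theorem}

\begin{theorem}\label{teo:dim}
Put $\NN_*=N+\max_{\xi\ne0}\sum_{\alpha\in R,\ \alpha\perp\xi}k(\alpha)$.
\begin{enumerate}[(a)]
\item If $\NN_*\le3$, then $\Dr\le C\Gr$ for all $V$.
\item If $\NN_*>3$, then there are a bounded and Green bounded $V\ge0$, a unit vector $\xi$, and $C,\varepsilon>0$ such that $\kV_t(0,t\xi)\le Ct^{-\varepsilon}h_t(0,t\xi)$ for $t\ge1$.
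\end{enumerate}
\end{theorem}

\begin{remark}\normalfont
For $R\ne\emptyset$ the condition $\NN_*\le3$ means that either $N=1$, or $N=2$ and $k\le1/2$. In these cases one can take $c=1$ in Theorem \ref{teo:green}. In all other cases a power-type loss as in Theorem \ref{teo:green}(c) really occurs, since $d(0,t\xi)^2/t=t$.
\end{remark}

We now let $V$ take negative values. Let $\cE$ be the quadratic form of $-\Delta_k$. A real $V\in L^1_{\rm loc}(dw)$ is \emph{strongly subcritical} if, for some $\varepsilon\in(0,1)$,
\begin{equation}\label{eq:sub}
\cE(\psi)+\int V\psi^2\,dw\ge\varepsilon\,\cE(\psi)\quad\text{for all real }\psi\in C_c^\infty(\RN).
\end{equation}
The notation $f\asymp g$ means that $f/g$ lies between two positive constants.

\begin{theorem}\label{teo:signed}
Let $V\in L^1_{\rm loc}(dw)$ be real valued.
\begin{enumerate}[(i)]
\item If $V$ is Green bounded, then the following are equivalent.
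\begin{enumerate}[(a)]
\item $V$ is strongly subcritical.
\item There are $c,C>0$ such that $\kV_t(\x,\y)\le Ch_{ct}(\x,\y)$.
\item There is $M\ge0$ such that
$$\big(2+d(\x,\y)^2/t\big)^{-M}\le\frac{\kV_t(\x,\y)}{h_t(\x,\y)}\le\big(2+d(\x,\y)^2/t\big)^{M}.$$
\end{enumerate}
\item If $V$ is Green bounded with drift, then {\rm(a)--(c)} are equivalent to $\kV_t\asymp h_t$.
\item If $V\le0$, then {\rm(b)} forces $V$ to be Green bounded, and $\kV_t\le Ch_t$ forces $V$ to be Green bounded with drift.
\end{enumerate}
\end{theorem}

Thus, \emph{for $V$ of constant sign, $\kV_t\asymp h_t$ if and only if $V$ is Green bounded with drift and strongly subcritical.} For $V\le0$ this seems to be new even when $R=\emptyset$, where the criteria known to us \cite{Zhang,MS,BDS} require the negative part of $V$ to be small. An elliptic counterpart is due to Frazier, Nazarov, and Verbitsky \cite{FNV}. For potentials that change sign we keep the assumption on $|V|$, so effects caused purely by oscillation are not treated.

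The bounds for $h_t$ used in \cite{DH} come from \cite{DH-heat} and have different Gaussian exponents on the two sides. We need bounds without this gap. Let $R_+$ be a positive subsystem, $\cC$ the corresponding closed Weyl chamber, and $\x^+$ the point of the orbit of $\x$ lying in $\cC$. Define
$$\Lambda^\sharp(\x,\y,t)=\max\prod_{j=0}^{p-1}\Big(1+\frac{\|\x-\y_j\|^2-d(\x,\y)^2}{t}\Big)^{-1}.$$
The maximum is over all sequences $\y=\y_0,\dots,\y_p$, $p\ge0$, in which each point is the image of the previous one under a reflection in $G$, and $\|\x-\y_p\|=d(\x,\y)$.

\begin{theorem}\label{teo:heat}
For every root system and every multiplicity function $k>0$,
$$h_t(\x,\y)\asymp t^{-N/2}e^{-d(\x,\y)^2/4t}\,\Lambda^\sharp(\x,\y,t)\prod_{\alpha\in R_+}\big(t+\ip\alpha{\x^+}\ip\alpha{\y^+}\big)^{-k(\alpha)}.$$
\end{theorem}

Optimal bounds of this kind were known in rank one, for $A_2$ \cite{GS2}, and for the dihedral groups \cite{AT}. The $G$-invariant version was conjectured by Graczyk and Sawyer \cite{GS}, who proved it for $A_n$. For general root systems, Langen \cite{Langen} obtained the upper bound for the Dunkl kernel within a chamber, one argument being fixed and regular.

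The system of differential equations that we use for Theorem \ref{teo:heat} goes back to R\"osler and de Jeu \cite{RJ}, and Anker and Trojan \cite{AT} applied a maximum principle to it. Products over chains of reflections were introduced in \cite{DH-heat}; reflection chains also occur, for another purpose, in \cite{JJLW}. Our main new ingredient is the counting argument of Lemma \ref{lem:regular}. The reduction of Theorem \ref{teo:drift} to bridges follows \cite{Zhang,BHJ,BDS}, and the potential in Theorem \ref{teo:dim}(b) is modelled on the paraboloid example of \cite{BDS}. Theorem \ref{teo:signed} is proved by a weighted energy estimate in the spirit of Davies \cite{Davies}, combined with an inequality of Li--Yau type (compare \cite{LQ}).

\section{Preliminaries}\label{sec:prel}

For Dunkl theory we refer to \cite{RV}, and for reflection groups to \cite{Hum}. Constants $C,c>0$ depend only on $N$, $R$, and $k$, unless we say otherwise.

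\subsection{Root systems and Weyl chambers}
We have $\|\alpha\|^2=2$, so the reflections are $\sigma_\alpha\x=\x-\ip\alpha\x\alpha$. Put $\gamma=\sum_{\alpha\in R_+}k(\alpha)$. The measure $dw$ is $G$-invariant and doubling, and
\begin{equation}\label{eq:balls}
w(B(\x,r))\asymp r^N\prod_{\alpha\in R}(|\ip\x\alpha|+r)^{k(\alpha)}.
\end{equation}
Let $\alpha_1,\dots,\alpha_n$ be the simple roots and $\omega_1,\dots,\omega_n\in\cC$ the dual basis of $\operatorname{span}R$. One has $d(\x,\y)=\|\x^+-\y^+\|$. For $\x,\y\in\cC$ and $g\in G$ set
$$a_g(\x,\y)=\ip\x{\y-g\y}\ge0,\qquad\text{so that}\qquad a_{\sigma_\alpha}(\x,\y)=\ip\alpha\x\ip\alpha\y.$$
If $a_g(\x,\y)=0$, then $\x$ and $g\y$ lie in a common closed chamber $g'\cC$ (see \cite[Lemma 2.1]{DH}). Hence
\begin{equation}\label{eq:common}
a_g(\x,\y)=0\quad\Longrightarrow\quad g'\x=\x\ \text{ and }\ g'\y=g\y\ \text{ for some }g'\in G.
\end{equation}

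A \emph{path from $g$} is a sequence $g=g_0,\dots,g_p=I$ in $G$ such that each $g_{j+1}g_j^{-1}$ is a reflection. If $g\ne I$, there is a simple root $\alpha$ with $g^{-1}\alpha\in-R_+$. Then $\sigma_\alpha g$ has smaller length than $g$, and $a_{\sigma_\alpha g}-a_g=\ip\alpha\x\ip{g^{-1}\alpha}\y\le0$. So from every $g$ there is a \emph{descending} path: one with $p<|G|$ along which $a_{g_j}$ does not increase.

\subsection{Dunkl kernel and Dunkl heat kernel}
The Dunkl kernel $E(\cdot,\y)$ is the analytic solution of
\begin{equation}\label{eq:eigen}
\partial_\xi f(\x)+\sum_{\alpha\in R_+}k(\alpha)\ip\alpha\xi\frac{f(\x)-f(\sigma_\alpha\x)}{\ip\alpha\x}=\ip\xi\y f(\x)\quad(\xi\in\RN),\qquad f(0)=1.
\end{equation}
It satisfies $E(\x,\y)=E(\y,\x)=E(g\x,g\y)$ and $E(r\x,\y)=E(\x,r\y)$. By R\"osler's theorem \cite{Ros},
\begin{equation}\label{eq:Rosler}
E(\x,\y)=\int e^{\ip\x\eta}\,d\mu_\y(\eta),
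\end{equation}
where $\mu_\y$ is a probability measure on the convex hull of the orbit of $\y$. The heat kernel is
\begin{equation}\label{eq:heat}
h_t(\x,\y)=\boldsymbol c_k^{-1}(2t)^{-\NN/2}e^{-(\|\x\|^2+\|\y\|^2)/4t}E(\x,\y/2t),
\end{equation}
with a constant $\boldsymbol c_k>0$. It is a symmetric transition density with respect to $dw$.

\subsection{Dunkl Laplacian and its quadratic form}
Write $f^\alpha=f\circ\sigma_\alpha$ and $j_\alpha(\z)=2k(\alpha)\ip\alpha\z^{-2}$. Then
\begin{equation}\label{eq:Delta}
\Delta_kf=\Delta f+\sum_{\alpha\in R_+}j_\alpha\big(\ip\alpha\z\,\partial_\alpha f+f^\alpha-f\big).
\end{equation}
This operator is essentially self-adjoint on $C_c^\infty(\RN)$ (see \cite{AH}), so $C_c^\infty(\RN)$ is a core for the domain $\cD$ of the form $\cE$ of $-\Delta_k$. All functions are taken real. For $f_1,f_2\in C_c^\infty(\RN)$,
$$\cE(f_1,f_2)=\int\ip{\nabla f_1}{\nabla f_2}\,dw+\frac12\sum_{\alpha\in R_+}\int j_\alpha(f_1-f_1^\alpha)(f_2-f_2^\alpha)\,dw.$$
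Multiplication by $\theta\in C_c^\infty(\RN)$ is bounded on $\cD$, because $j_\alpha(\theta-\theta^\alpha)^2$ is bounded. By direct computation and density, for $f\in\cD$,
\begin{equation}\label{eq:IMS}
\cE(f\theta)-\cE(f,f\theta^2)=\int f^2\|\nabla\theta\|^2\,dw+\frac12\sum_{\alpha\in R_+}\int j_\alpha ff^\alpha(\theta-\theta^\alpha)^2\,dw.
\end{equation}

\subsection{Green bounded potentials}
The doubling property gives $\int\cG_s(\x,\z)\,dw(\z)\asymp1$ and
\begin{equation}\label{eq:G}
\begin{gathered}
\cG_s(\x,\z)\le C_A\cG_{s'}(\x,\z)\ \text{ if }s\le s'\le As,\qquad \cG_s(\x,\z)\le C\cG_{2s}(\z,\x),\\
\cG_s(\x,\z)\le C\cG_{2s}(\x',\z)\ \text{ if }d(\x,\x')\le\sqrt s.
\end{gathered}
\end{equation}
Averaging the first inequality over $s'\in[s,2s]$, we get
\begin{equation}\label{eq:onescale}
\cG_sV(\x)\le C\Gr/s.
\end{equation}
We also recall from \cite[Proposition 7.1]{DH} that
\begin{equation}\label{eq:Greenh}
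\Gr\asymp\sup_{\x}\int_0^\infty\!\!\int h_s(\x,\z)|V(\z)|\,dw(\z)\,ds.
\end{equation}

\section{Upper and lower bounds for the Dunkl kernel}

For $\x,\y\in\cC$ and $g\in G$ put $\phi_g(\x,\y)=e^{-\ip\x\y}E(\x,g\y)$.

\begin{theorem}\label{teo:E}
Uniformly in $\x,\y\in\cC$ and $g\in G$,
$$\phi_g(\x,\y)\asymp\prod_{\alpha\in R_+}\big(1+\ip\alpha\x\ip\alpha\y\big)^{-k(\alpha)}\cdot\max\prod_{j=0}^{p-1}\big(1+a_{g_j}(\x,\y)\big)^{-1},$$
where the maximum is over all paths from $g$.
\end{theorem}

The maximum is attained on a path without repetitions, so that $p<|G|$. It is at most $1$, and it equals $1$ for $g=I$. Summing over $g$ therefore gives the estimate conjectured in \cite{GS}:
$$\sum_{g\in G}E(\x,g\y)\asymp e^{\ip\x\y}\prod_{\alpha\in R_+}\big(1+\ip\alpha\x\ip\alpha\y\big)^{-k(\alpha)}.$$

In the proof we may assume $R\ne\emptyset$. Fix $\x,\y\in\cC$ and write $a_g=a_g(\x,\y)$ and $\phi_g(r)=\phi_g(r\x,\y)$ for $r\ge0$. Taking $\xi=\x$ in \eqref{eq:eigen} at the point $r\x$, we obtain
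\begin{equation}\label{eq:ODE}
r\phi_g'+(ra_g+\gamma)\phi_g=\sum_{\alpha\in R_+}k(\alpha)\phi_{\sigma_\alpha g},\qquad\phi_g(0)=1.
\end{equation}
By \eqref{eq:Rosler}, $\phi_g>0$ and $\phi_g'\le0$.

\subsection{Comparison between chambers}
Let $\lambda_g(r)$ be the maximum of $\prod_{j<p}(1+ra_{g_j}/2\gamma)^{-1}$ over all paths from $g$. From the definition and the existence of descending paths we see that
\begin{equation}\label{eq:lambda}
\begin{gathered}
(1+ra_g/2\gamma)^{-|G|}\le\lambda_g(r)\le(1+ra_g/2\gamma)^{-1},\qquad \lambda_{\sigma_\alpha g}(r)\le(1+ra_g/2\gamma)\lambda_g(r),\\
\lambda_g(r')\le(r/r')^{|G|}\lambda_g(r)\quad\text{for }0<r'\le r.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:chambers}
We have $\phi_g(r)\asymp\lambda_g(r)\phi_I(r)$.
\end{lemma}

\begin{proof}
Since $\phi_g'\le0$, \eqref{eq:ODE} gives $\phi_{\sigma_\alpha g}\le C(1+ra_g)\phi_g$. Iterating this along an optimal path yields $\lambda_g\phi_I\le C\phi_g$. Iterating it backwards along a descending path yields
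\begin{equation}\label{eq:crude}
\phi_g(r)\le C(1+ra_g)^{|G|}\phi_I(r).
\end{equation}

Fix $r_0>0$, and let $(r,g)$ maximize $F(r,g)=r^\gamma\phi_g(r)/\lambda_g(r)$ on $[0,r_0]\times G$. Then $r>0$. For $r'<r$, maximality and \eqref{eq:lambda} give $(r')^{\gamma+|G|}\phi_g(r')\le r^{\gamma+|G|}\phi_g(r)$. Hence $-r\phi_g'(r)\le(\gamma+|G|)\phi_g(r)$. Maximality and \eqref{eq:lambda} also give $\phi_{\sigma_\alpha g}(r)\le(1+ra_g/2\gamma)\phi_g(r)$. Inserting both in \eqref{eq:ODE}, we find
$$ra_g+\gamma\le\gamma+|G|+\gamma+ra_g/2,$$
that is, $ra_g\le2(\gamma+|G|)$. Now \eqref{eq:lambda} and \eqref{eq:crude} show that $F(r,g)\le Cr^\gamma\phi_I(r)$. The function $r^\gamma\phi_I(r)$ is increasing, by \eqref{eq:ODE} with $a_I=0$. Thus $F(r_0,g')\le Cr_0^\gamma\phi_I(r_0)$ for every $g'\in G$, which is the upper bound.
\end{proof}

\subsection{The positive chamber}
Put $x_i=\ip{\alpha_i}\x$, $y_j=\ip{\alpha_j}\y$, and $c_{ij}(g)=a_g(\omega_i,\omega_j)\ge0$. Then $a_g=\sum_{i,j}c_{ij}(g)x_iy_j$, so
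$$a_g\asymp b_g:=\max\{x_iy_j:c_{ij}(g)>0\}\qquad(\max\emptyset=0).$$
For $r>0$ let $G_r=\{g\in G:rb_g\le1\}$. These sets contain $I$ and decrease with $r$. They need not be subgroups, but they have the following regularity.

\begin{lemma}\label{lem:regular}
The sum $\kappa(r)=\sum_{\alpha\in R_+,\ \sigma_\alpha g\notin G_r}k(\alpha)$ is the same for all $g\in G_r$.
\end{lemma}

\begin{proof}
Number the simple roots so that $x_1\ge\dots\ge x_n$. Put $\mathbf p_0=0$ and
$$\mathbf p_l=\omega_1+\dots+\omega_l,\qquad\mathbf q_l=\sum_{j:\ rx_ly_j>1}\omega_j\qquad(1\le l\le n).$$
An element $g$ lies in $G_r$ if and only if $c_{ij}(g)=0$ whenever $rx_iy_j>1$. Equivalently, $a_g(\mathbf p_l,\mathbf q_l)=0$ for all $l$. In that case also $a_g(\mathbf p_{l-1},\mathbf q_l)=0$.

Let $R(\vv)=\{\alpha\in R:\ip\alpha\vv\ne0\}$. For each root $\alpha$ the numbers $\ip\alpha{\omega_i}$ are all non-negative or all non-positive. Hence the sets $R(\mathbf p_l)$ increase with $l$, and the sets $R(g\mathbf q_l)=gR(\mathbf q_l)$ decrease.

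Let $g\in G_r$. Then $a_{\sigma_\alpha g}(\mathbf p_l,\mathbf q_l)=\ip\alpha{\mathbf p_l}\ip\alpha{g\mathbf q_l}$. So the roots $\alpha\in R$ with $\sigma_\alpha g\notin G_r$ form the set
$$\bigcup_lR(\mathbf p_l)\cap R(g\mathbf q_l)=\bigsqcup_l\big(R(\mathbf p_l)\setminus R(\mathbf p_{l-1})\big)\cap R(g\mathbf q_l).$$
With $k(A)=\sum_{\alpha\in A}k(\alpha)$, its total multiplicity is
$$\sum_l\Big[k\big(R(\mathbf p_l)\cap R(g\mathbf q_l)\big)-k\big(R(\mathbf p_{l-1})\cap R(g\mathbf q_l)\big)\Big].$$
For $\mathbf p\in\{\mathbf p_{l-1},\mathbf p_l\}$, \eqref{eq:common} provides $g'\in G$ with $R(\mathbf p)\cap R(g\mathbf q_l)=g'\big(R(\mathbf p)\cap R(\mathbf q_l)\big)$. Since $k$ is $G$-invariant, no term of the sum depends on $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:E}]
By Lemma \ref{lem:chambers} it suffices to estimate $\phi_I(1)$. Split $(0,1]$ into at most $|G|$ intervals on each of which $G_r$ is a fixed set $G'$. On such an interval let $\Phi=\sum_{g\in G'}\phi_g$. By Lemma \ref{lem:chambers}, $\Phi\asymp\phi_I$.

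Sum \eqref{eq:ODE} over $g\in G'$. The differences $\phi_{\sigma_\alpha g}-\phi_g$ with both $g$ and $\sigma_\alpha g$ in $G'$ cancel in pairs, and Lemma \ref{lem:regular} gives
$$r\Phi'+\kappa(r)\Phi=-\sum_{g\in G'}ra_g\phi_g+\sum_{g\in G'}\ \sum_{\alpha\in R_+,\ \sigma_\alpha g\notin G'}k(\alpha)\phi_{\sigma_\alpha g}.$$
For $g\notin G'$ we have $\phi_g\le C(rb_g)^{-1}\Phi$, by Lemma \ref{lem:chambers} and \eqref{eq:lambda}. Therefore
$$\Big|r\frac{\Phi'(r)}{\Phi(r)}+\kappa(r)\Big|\le C\sum_{g:\ b_g>0}\min\big(rb_g,(rb_g)^{-1}\big).$$
The integral of the right-hand side over $(0,\infty)$ against $dr/r$ is at most $2C|G|$. Integrate over each interval, use $\Phi\asymp\phi_I$ at its endpoints, and compute $\kappa(r)$ at $g=I$. The result is
$$\log\phi_I(1)=-\int_0^1\kappa(r)\frac{dr}r+O(1)=-\sum_{\alpha\in R_+}k(\alpha)\log^+b_{\sigma_\alpha}+O(1).$$
As $b_{\sigma_\alpha}\asymp\ip\alpha\x\ip\alpha\y$, the theorem follows.
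\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:heat}]
We may assume that $\x\in\cC$. If $\y=g\y^+$, then \eqref{eq:heat} reads
$$h_t(\x,\y)=\boldsymbol c_k^{-1}(2t)^{-\NN/2}e^{-d(\x,\y)^2/4t}\phi_g(\x,\y^+/2t).$$
Moreover, $\|\x-g'\y^+\|^2-d(\x,\y)^2=2a_{g'}(\x,\y^+)$. Each path from $g$ gives a sequence $\y_j=g_j\y^+$ as in the definition of $\Lambda^\sharp$. Conversely, such a sequence ends at some $g_p$ with $a_{g_p}(\x,\y^+)=0$, and continuing by a descending path adds only factors equal to $1$. It remains to apply Theorem \ref{teo:E}.
\end{proof}

We shall use the following immediate consequences of the two theorems.

\begin{corollary}\label{coro:slow}
{\rm(a)} For fixed $c>0$ we have $h_{ct}(\x,\y)\asymp e^{(1-1/c)d(\x,\y)^2/4t}h_t(\x,\y)$.

{\rm(b)} We have $\phi_g\le C\phi_I$ on $\cC\times\cC$.

{\rm(c)} Let $\z,\z',\uu\in\cC$ and $A\ge1$. If $1+a_{g'}(\z',\uu)\le A(1+a_{g'}(\z,\uu))$ for all $g'\in G$, then $\phi_g(\z,\uu)\le CA^{\gamma+|G|}\phi_g(\z',\uu)$ for all $g\in G$.
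\end{corollary}

\section{Dunkl bridges and the Feynman--Kac formula}\label{sec:bridge}

\subsection{The Feynman--Kac formula}
For $0\le V\in L^1_{\rm loc}(dw)$, the operator $L$ is defined by the form $\cE(\psi)+\int V\psi^2\,dw$ on $\cD\cap L^2(V\,dw)$. By \cite[Theorems 4.1 and 5.1]{DH}, $e^{-tL}$ has a kernel $\kV_t$, which is continuous when $V$ is bounded and is in general the pointwise limit of the kernels for $\min(V,n)$. Adding a constant covers potentials bounded below. For an arbitrary real $V\in L^1_{\rm loc}(dw)$ we let $\kV_t\in[0,\infty]$ be the increasing limit of the kernels for $\max(V,-n)$.

The \emph{bridge} from $\x$ to $\y$ of length $t$ is the Markov process $(X_s)_{0<s<t}$ whose finite-dimensional distributions have the densities
$$h_{s_1}(\x,\z_1)h_{s_2-s_1}(\z_1,\z_2)\cdots h_{t-s_n}(\z_n,\y)/h_t(\x,\y).$$
It is continuous in probability, so we may take a measurable version. For $V$ bounded below,
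\begin{equation}\label{eq:FK}
\kV_t(\x,\y)=h_t(\x,\y)\,\EE\exp\Big(-\int_0^tV(X_s)\,ds\Big).
\end{equation}
Indeed, for bounded $V$, expanding the exponential gives the perturbation series of $e^{-tL}$, and the general case follows by monotone convergence. In particular these kernels are symmetric, decrease as $V$ increases, and satisfy the semigroup identity pointwise. The density of $X_s$ is
$$\beta_s(\z)=h_s(\x,\z)h_{t-s}(\z,\y)/h_t(\x,\y).$$
Put $S(t,\x,\y)=\int_0^t\int\beta_s|V|\,dw\,ds$. By \eqref{eq:FK}, Jensen's inequality, and $e^r\ge1+r$,
\begin{equation}\label{eq:Jensen}
\kV_t\ge e^{-S}h_t\ \text{ for every }V,\qquad\kV_t\ge(1+S)h_t\ \text{ for }V\le0.
\end{equation}

\subsection{Bounds for the bridge}
For $0<s<t$ set
$$\tau=\frac{s(t-s)}t,\qquad\m=\frac{(t-s)\x^++s\y^+}t\in\cC,\qquad\uu=\frac\x{2s},\qquad\vv=\frac\y{2(t-s)}.$$
By \eqref{eq:heat},
\begin{equation}\label{eq:beta}
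\beta_s(\z)={\rm const}\cdot e^{-\|\z\|^2/4\tau}E(\z,\uu)E(\z,\vv),\qquad\uu^++\vv^+=\m/2\tau.
\end{equation}

\begin{proposition}\label{prop:bridge}
For all $\x,\y,\z\in\RN$ and $0<s<t$,
\begin{equation}\label{eq:bridge}
\beta_s(\z)\le C\cG_{8\tau}(\m,\z),\qquad\sum_{g\in G}\beta_s(g\z)\ge c\,\cG_{2\tau}(\m,\z).
\end{equation}
If $\x,\y,\z\in\cC$, then $\beta_s(\z)\ge c\,\cG_{2\tau}(\m,\z)$.
\end{proposition}

\begin{proof}
Let $\z\in\cC$ and $\delta=\|\z-\m\|/\sqrt\tau$. Given $g$, write $g^{-1}\uu=g_1\uu^+$ and $g^{-1}\vv=g_2\vv^+$. By \eqref{eq:beta},
\begin{equation}\label{eq:beta2}
\beta_s(g\z)={\rm const}\cdot e^{-\delta^2/4}\phi_{g_1}(\z,\uu^+)\phi_{g_2}(\z,\vv^+),
\end{equation}
with a constant independent of $g$ and $\z$. For $g'\in G$ let $A=a_{g'}(\m,\uu^+)$ and $B=a_{g'}(\z,\uu^+)$. Since $\m-2\tau\uu^+\in\cC$,
$$A\ge2\tau a_{g'}(\uu^+,\uu^+)=\tau\|\uu^+-g'\uu^+\|^2.$$
Hence $|A-B|\le\delta\sqrt A$. This implies $1+B\le(1+\delta)(1+A)$ and $1+A\le2(1+\delta)^2(1+B)$. The same holds with $\vv^+$ in place of $\uu^+$. By Corollary \ref{coro:slow}(c), the last two factors in \eqref{eq:beta2} differ from their values at $\m$ by at most a constant times a fixed power of $1+\delta$. Therefore
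$$c\,e^{-\delta^2/2}\beta_s(g\m)\le\beta_s(g\z)\le Ce^{-\delta^2/8}\beta_s(g\m).$$
Integrate over $\z\in\cC$ and sum over $g$. Since $\int\beta_s\,dw=1$, we get $\sum_g\beta_s(g\m)\asymp w(B(\m,\sqrt\tau))^{-1}$, and \eqref{eq:bridge} follows. If $\x,\y\in\cC$, then $\beta_s(g\m)\le C\beta_s(\m)$ by \eqref{eq:beta2} and Corollary \ref{coro:slow}(b). This proves the last assertion.
\end{proof}

\section{Schr\"odinger semigroups with non-negative potentials}

\subsection{Potentials along bridges}
In this subsection $V$ is any measurable function.

\begin{lemma}\label{lem:tube}
For $A\ge1$,
$$\int_0^t\cG_{A\tau}V(\m)\,ds\le C_A\min\Big\{\Dr,\ \Gr\log\big(2+d(\x,\y)^2/t\big)\Big\}.$$
By \eqref{eq:bridge}, the same bound holds for $S(t,\x,\y)$.
\end{lemma}

\begin{proof}
By symmetry we only consider $s\le t/2$. There $s/2\le\tau\le s$ and $\m=\x^++s\xi$, where $\xi=(\y^+-\x^+)/t$. By \eqref{eq:G} the integrand is at most $C\cG_{As}V(\x^++s\xi)$, and a change of variables gives the first bound. For $s\le\|\xi\|^{-2}$ the integrand is at most $C\cG_{2As}V(\x^+)$, again by \eqref{eq:G}. For larger $s$ it is at most $C\Gr/s$, by \eqref{eq:onescale}. Since $t\|\xi\|^2=d(\x,\y)^2/t$, the second bound follows.
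\end{proof}

\begin{proposition}\label{prop:S}
We have $S^*:=\sup_{t,\x,\y}S(t,\x,\y)\asymp\Dr$.
\end{proposition}

\begin{proof}
It remains to prove that $\Dr\le CS^*$. Let $\x$ and $\y=\x+t\xi$ lie in $\cC$. The density of the bridge from $g\x$ to $g\y$ at the point $g\z$ is $\beta_s(\z)$. So the last assertion of Proposition \ref{prop:bridge} gives
$$|G|S^*\ge\int_0^t\int_\cC\beta_s(\z)\sum_g|V(g\z)|\,dw(\z)\,ds\ge c\int_0^{t/2}\cG_sV(\x+s\xi)\,ds.$$
Taking $\xi=0$ and $t\to\infty$, we get $\Gr\le CS^*$, because $\cG_sV$ is $G$-invariant. By \eqref{eq:onescale}, the integral over any interval $[s_0,2s_0]$ is therefore at most $CS^*$. Consequently,
\begin{equation}\label{eq:segment}
\int_0^T\cG_sV(\x+s\xi)\,ds\le CS^*
\end{equation}
whenever $T\le\infty$ and $\{\x+s\xi:0\le s<T\}$ lies in one closed chamber.

An arbitrary ray $\x+s\xi$ is cut by times $0=s_0<s_1<\dots<s_{p+1}=\infty$, with $p\le|R_+|$, into pieces that lie in closed chambers. The first piece is covered by \eqref{eq:segment}. For $j\ge1$ the interval $[s_j,2s_j]$ contributes at most $CS^*$. For $2s_j\le s\le s_{j+1}$ we have $\cG_s\le C\cG_{2(s-s_j)}$, so this part is covered by \eqref{eq:segment} with starting point $\x+s_j\xi$ and velocity $\xi/2$.
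\end{proof}

\subsection{Proofs of Theorems \ref{teo:green} and \ref{teo:drift}}
Let $V\ge0$ and $V_n=\min(V,n)$. The Duhamel formula for $V_n$ and the inequality $k_t^{\{V_n\}}\ge\kV_t$ give, on letting $n\to\infty$,
\begin{equation}\label{eq:Duhamel}
\int_0^t\int h_s(\x,\z)V(\z)\kV_{t-s}(\z,\y)\,dw(\z)\,ds\le h_t(\x,\y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{teo:green}]
The implication (d)$\implies$(c), with $M=C\Gr$, follows from \eqref{eq:Jensen} and Lemma \ref{lem:tube}. Corollary \ref{coro:slow}(a) gives (c)$\implies$(b), and (b)$\implies$(a) is trivial. For (a)$\implies$(d), as in \cite{DH}, insert (a) in \eqref{eq:Duhamel}, integrate in $\y$, and use \eqref{eq:Greenh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:drift}]
If $\Dr<\infty$, apply \eqref{eq:Jensen} and Lemma \ref{lem:tube}. If $h_t\le C\kV_t$, then \eqref{eq:Duhamel} gives $S^*\le C$, and we apply Proposition \ref{prop:S}.
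\end{proof}

\subsection{Proof of Theorem \ref{teo:dim}}

\begin{proof}[Proof of {\rm(a)}]
By compactness there is $\varepsilon_0>0$ such that, for every $\z\ne0$, the roots with $|\ip\alpha\z|<\varepsilon_0\|\z\|$ do not span $\RN$. Their total multiplicity is thus at most $\NN_*-N\le3-N$. By \eqref{eq:balls},
\begin{equation}\label{eq:three}
w(B(\z,\rho))\le C(\rho/\rho')^3w(B(\z,\rho'))\quad\text{for }0<\rho'\le\rho\le\|\z\|.
\end{equation}
By \eqref{eq:G} and \eqref{eq:dsum}, $\int_0^\infty\cG_s(\x+s\xi,\z)\,ds$ is at most a constant times the sum over $g\in G$ of
$$K_g=\int_0^\infty w(B(\z,\sqrt s))^{-1}e^{-(r-s\|\xi\|)^2/2s}\,ds,\qquad r=\|\z-g\x\|.$$
Let $\rho=\min(r,\|\z\|)$, which is positive for almost every $\z$. We use \eqref{eq:three} and the identity $\int_0^\infty s^{-3/2}e^{-(r-s\|\xi\|)^2/2s}\,ds=\sqrt{2\pi}/r$. They show that the part of $K_g$ over $(0,\rho^2)$ is at most $C\rho^2/w(B(\z,\rho))$. Hence
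$$K_g\le C\int_{\rho^2}^\infty\frac{ds}{w(B(\z,\sqrt s))}\le C\int_0^\infty\big(\cG_s(\x,\z)+\cG_s(0,\z)\big)\,ds,$$
because $\z$ is within distance $\rho$ of $g\x$ or of $0$. Integration against $|V|\,dw$ completes the proof.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Choose a unit vector $\xi\in\cC$ with $D:=N+\sum_{\alpha\in R,\ \alpha\perp\xi}k(\alpha)>3$. Define
$$T_j=\{\z:d(\z,s\xi)\le2^j\text{ for some }s\in[4^j,4^{j+1}]\},\qquad V=\sum_{j\ge1}4^{-j}\mathbf 1_{T_j}.$$

\emph{Step 1: $V$ is Green bounded.} Let $\x\in\cC$ and $r=2^j$. The set $T_j\cap\cC$ lies in a cylinder of radius $r$ and length $5r^2$ with axis $\mathbb R\xi$. On it, $|\ip\alpha\z|\le\sqrt2r$ for $\alpha\perp\xi$. So, by \eqref{eq:balls}, the density of $dw$ at $\z$ is at most $Cr^{D-N}s^{-D/2}w(B(\z,\sqrt s))$. Together with \eqref{eq:G} this gives
\begin{equation}\label{eq:Tj}
\cG_s\mathbf 1_{T_j}(\x)\le Cr^{D-N}s^{-D/2}\int_{T_j\cap\cC}e^{-\|\x-\z\|^2/2s}\,d\z.
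\end{equation}
Use \eqref{eq:Tj} for $s\ge r^2$ and the bound $\cG_s\mathbf 1_{T_j}\le C$ for $s\le r^2$. Since $D>3$,
$$4^{-j}\int_0^\infty\cG_s\mathbf 1_{T_j}(\x)\,ds\le C+Cr^{D-3}\int_{\mathbb R}(r+|\rho|)^{2-D}\,d\rho\le C.$$
For all but at most three indices $j$ we have $\|\x\|\notin[r^2/4,6r^2]$, and hence $\operatorname{dist}(\x,T_j)\ge r^2/4$. For these $j$, \eqref{eq:Tj} improves the bound to $Cr^{-2}r^{D-N}r^{N+1}r^{2(2-D)}=Cr^{3-D}$, which is summable.

\emph{Step 2: decay.} Consider the bridge from $0$ to $t\xi$ of length $t$. For $j\ge1$ with $4^{j+1}\le t/2$ put
$$Z_j=2^{-j}d(X_{4^j},4^j\xi),\qquad Y_j=4^{-j}\int_{4^j}^{4^{j+1}}\mathbf 1_{T_j}(X_s)\,ds\in[0,3],$$
and define $Z_{j+1}$ by the same formula. Let $\EE_j$ denote conditional expectation given the process up to time $4^j$. Given $X_{4^j}=\z$, the rest of the process is a bridge from $\z$ to $t\xi$. At a time $s\in[2\cdot4^j,4^{j+1}]$ its parameters satisfy
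$$\m-s\xi=\frac{t-s}{t-4^j}(\z^+-4^j\xi),\qquad\|\m-s\xi\|\le2^jZ_j,\qquad\tfrac12 4^j\le\tau\le3\cdot4^j.$$
The upper bound in \eqref{eq:bridge} gives $\EE_jZ_{j+1}\le Z_j/2+A$ with a constant $A$, and also $\EE Z_1\le C$. If $Z_j\le4A$, the lower bound in \eqref{eq:bridge} and doubling give $\EE_jY_j\ge c$. As $e^{-Y}\le1-Y/4$ on $[0,3]$, we then have $\EE_je^{-Y_j}\le1-c_1$ for some $c_1\in(0,1)$.

Put $\eta=c_1/(2A)$. Considering $Z_j\le4A$ and $Z_j>4A$ separately, we find a constant $\lambda<1$ such that
$$\EE_j\big[e^{-Y_j}(1+\eta Z_{j+1})\big]\le1-c_1\mathbf 1_{\{Z_j\le4A\}}+\eta A+\eta Z_j/2\le\lambda(1+\eta Z_j).$$
Iteration yields $\EE\exp(-\sum_jY_j)\le C\lambda^{\log_4t}$. Since $\int_0^tV(X_s)\,ds\ge\sum_jY_j$, the claim follows from \eqref{eq:FK}.
\end{proof}

\section{Schr\"odinger semigroups with signed potentials}

\subsection{Estimates of quadratic forms}

\begin{lemma}\label{lem:Schur}
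Let $L'$ be a self-adjoint operator on $L^2(dw)$ with form $\cE'$, whose semigroup has a kernel between $0$ and $C_0h_{c_0t}$. Then $\int|V|\psi^2\,dw\le C'\Gr\,\cE'(\psi)$ on the form domain, where $C'$ depends on $C_0$ and $c_0$.
\end{lemma}

\begin{proof}
The semigroup is uniformly bounded, so $L'\ge0$. Let $W=\min(|V|,n)$ and $\lambda>0$. By \eqref{eq:Greenh}, $(L'+\lambda)^{-1}W\le C'\Gr$ pointwise. Schur's test with the function $W^{1/2}$ shows that $W^{1/2}(L'+\lambda)^{-1}W^{1/2}$ has norm at most $C'\Gr$. Thus $\int W\psi^2\,dw\le C'\Gr(\cE'(\psi)+\lambda\|\psi\|_2^2)$. Let $\lambda\to0$ and $n\to\infty$.
\end{proof}

In particular, for Green bounded $V$ we have $\int|V|\psi^2\,dw\le C\Gr\,\cE(\psi)$, and \eqref{eq:sub} extends to $\psi\in\cD$. The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:variance}
For $\z\in\cC$ and $\uu\in\RN$ we have $\|\nabla_\z\log E(\z,\uu)-\uu^+\|^2\le C\Delta_\z\log E(\z,\uu)$, where $\Delta$ is the Euclidean Laplacian.
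\end{lemma}

Fix $\x,\y$ and $0<s<t$, and introduce the smooth functions
$$\varphi=\sqrt{\beta_s},\qquad U=-\Delta_k\varphi/\varphi,\qquad P=\NN/(4\tau)-U.$$

\begin{lemma}\label{lem:P}
There is $c_2\in(0,1/16]$ such that $P(\z)\ge c_2\,d(\z,\m)^2/\tau^2$.
\end{lemma}

\begin{proof}
Replacing $\x,\y,\z$ by $g\x,g\y,g\z$, we may assume that $\z\in\cC$. By \eqref{eq:beta},
$$\log\varphi={\rm const}-\frac{\|\z\|^2}{8\tau}+\frac\ell2,\qquad\ell(\z)=\log E(\z,\uu)+\log E(\z,\vv).$$
The function $\ell$ is convex by \eqref{eq:Rosler}, so \eqref{eq:Delta} gives $\Delta_k\ell\ge\Delta\ell\ge0$. Since $\varphi^\alpha/\varphi-1\ge\log\varphi^\alpha-\log\varphi$, we also have $\Delta_k\varphi/\varphi\ge\Delta_k\log\varphi+\|\nabla\log\varphi\|^2$. Finally, $\Delta_k\|\z\|^2=2\NN$. Altogether,
$$P\ge\|\nabla\log\varphi\|^2+\tfrac12\Delta\ell.$$
On the other hand, $(\m-\z)/4\tau=\nabla\log\varphi-\frac12(\nabla\ell-\uu^+-\vv^+)$. By Lemma \ref{lem:variance}, the squared norm of this vector is at most $CP$.
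\end{proof}

\begin{proposition}\label{prop:form}
Let $V$ be Green bounded and satisfy \eqref{eq:sub}. Put $A=2/c_2$. There is $K$, depending on $V$ only through $\varepsilon$ and an upper bound for $\Gr$, such that for all compactly supported $\psi\in\cD$,
$$\int(U-V)\psi^2\,dw\le\cE(\psi)+K\,\cG_{A\tau}V(\m)\,\|\psi\|_2^2.$$
\end{proposition}

\begin{proof}
Let $H=-\Delta_k+P-\NN/(4\tau)$. Its form is $\mathfrak h(\psi)=\cE(\psi)-\int U\psi^2\,dw$ on $\cD\cap L^2(P\,dw)$. As $P$ is continuous, radial cut-offs show that $C_c^\infty(\RN)$ is a form core. For $\psi$ in this core, apply \eqref{eq:IMS} with $\theta=\psi/\varphi$ and $f=\varphi$, cut off outside a large ball. This gives $\mathfrak h(\psi)\ge0$, so $H\ge0$.

Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is the spectral projection of $\psi$ for $H$ onto $[0,B/\tau]$, and $B$ will be chosen below. Since $U\le\NN/(4\tau)$,
$$\cE(\psi_1)\le\mathfrak h(\psi_1)+\frac\NN{4\tau}\|\psi_1\|_2^2\le\Big(1+\frac\NN{4B}\Big)\mathfrak h(\psi_1)\le\Big(1+\frac\NN{4B}\Big)\mathfrak h(\psi).$$
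For $\eta>0$, \eqref{eq:sub} and Lemma \ref{lem:Schur} give
\begin{align*}
-\int V\psi^2\,dw&\le-\int V\psi_1^2\,dw+\eta\int|V|\psi_1^2\,dw+(1+\eta^{-1})\int|V|\psi_0^2\,dw\\
&\le(1-\varepsilon+C\eta\Gr)\,\cE(\psi_1)+(1+\eta^{-1})\int|V|\psi_0^2\,dw.
\end{align*}
Choose $\eta$ with $C\eta\Gr\le\varepsilon/2$, and $B$ with $(1-\varepsilon/2)(1+\NN/4B)\le1$. The first term is then at most $\mathfrak h(\psi)$.

For the second term, note that $\psi_0=e^{-\tau H}\tilde\psi$ with $\|\tilde\psi\|_2\le e^B\|\psi\|_2$. By the Cauchy--Schwarz inequality,
$$\psi_0(\z)^2\le e^{2B+\NN/2}\,k^{\{P\}}_{2\tau}(\z,\z)\,\|\psi\|_2^2.$$
Let $(X_r)$ be the bridge from $\z$ to $\z$ of length $2\tau$. By Lemma \ref{lem:P},
$$2\tau P(X_r)\ge c_2\,d(\z,\m)^2/\tau-d(X_r,\z)^2/8\tau.$$
The time parameter $r(2\tau-r)/2\tau$ of this bridge is at most $\tau/2$, so \eqref{eq:bridge} gives $\EE\,e^{d(X_r,\z)^2/8\tau}\le C$. Now \eqref{eq:FK}, Jensen's inequality in the time variable, Theorem \ref{teo:heat}, and \eqref{eq:G} yield
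$$k^{\{P\}}_{2\tau}(\z,\z)\le\frac{h_{2\tau}(\z,\z)}{2\tau}\int_0^{2\tau}\EE\,e^{-2\tau P(X_r)}\,dr\le C\frac{e^{-c_2d(\z,\m)^2/\tau}}{w(B(\z,\sqrt\tau))}\le C\cG_{A\tau}(\m,\z).$$
Hence $\int|V|\psi_0^2\,dw\le Ce^{2B}\cG_{A\tau}V(\m)\|\psi\|_2^2$, and the proof is complete.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
With the assumptions and notation of Proposition \ref{prop:form},
$$\kV_t(\x,\y)\le h_t(\x,\y)\exp\Big(K\int_0^t\cG_{A\tau}V(\m)\,ds\Big).$$
\end{proposition}

\begin{proof}
The potentials $\max(V,-n)$ satisfy the assumptions with the same constants, so we may assume that $V\ge-n$. The form domain of $L$ is $\cD$, by Lemma \ref{lem:Schur}. Put
$$p=h_s(\x,\cdot),\qquad q=h_{t-s}(\cdot,\y),\qquad\rho=\sqrt{q/p},\qquad f=\kV_s(\x,\cdot),\qquad F(s)=\int f^2\rho^2\,dw.$$
Since $f\le e^{ns}p$, we have $f^2\rho^2\le e^{2ns}pq$ and $F(s)\le e^{2ns}h_t(\x,\y)$. The function $\varphi$ is a constant multiple of $\sqrt{pq}$, and $\partial_s\log\rho=-\frac12(\Delta_kp/p+\Delta_kq/q)$. Computing $\Delta_k\sqrt{pq}$ from \eqref{eq:Delta}, we get
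\begin{equation}\label{eq:U}
U=\partial_s\log\rho+\|\nabla\log\rho\|^2+\frac12\sum_{\alpha\in R_+}j_\alpha\Big(\sqrt{p^\alpha/p}-\sqrt{q^\alpha/q}\Big)^2.
\end{equation}

Let $\chi\in C_c^\infty(\RN)$ be radial, and put $\theta=\rho\chi$ and $\psi=f\theta$. By the semigroup identity, $s\mapsto f$ is continuously differentiable in $L^2(dw)$, with $f\in\cD$ and $\partial_sf=-Lf$. Hence
$$\frac12\frac d{ds}\|\psi\|_2^2=-\cE(f,f\theta^2)+\int(\partial_s\log\rho-V)\psi^2\,dw.$$
We apply \eqref{eq:IMS}. We have $2ff^\alpha\le f^2p^\alpha/p+(f^\alpha)^2p/p^\alpha$, and the measure $j_\alpha(\theta-\theta^\alpha)^2\,dw$ is $\sigma_\alpha$-invariant. Therefore
$$\int j_\alpha ff^\alpha(\theta-\theta^\alpha)^2\,dw\le\int j_\alpha f^2\frac{p^\alpha}p(\theta-\theta^\alpha)^2\,dw=\int j_\alpha\Big(\sqrt{p^\alpha/p}-\sqrt{q^\alpha/q}\Big)^2\psi^2\,dw.$$
By \eqref{eq:U} and Proposition \ref{prop:form},
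$$\frac12\frac d{ds}\|\psi\|_2^2\le-\cE(\psi)+\int(U-V)\psi^2\,dw+r_\chi\le K\cG_{A\tau}V(\m)\|\psi\|_2^2+r_\chi,$$
where $r_\chi=\int f^2\rho^2\big(\|\nabla\chi\|^2+2\chi\ip{\nabla\chi}{\nabla\log\rho}\big)\,dw$.

By \eqref{eq:Rosler} and \eqref{eq:heat}, $\nabla\log\rho$ grows at most linearly in $\z$, while $f^2\rho^2$ has Gaussian decay. Both hold locally uniformly in $s\in(0,t)$. So $r_\chi\to0$ locally uniformly as $\chi$ runs through dilates of a fixed cut-off increasing to $1$. Integrate the inequality in $s$, pass to the limit, and apply Gronwall's lemma. Since $\limsup_{s\to0}F(s)\le h_t(\x,\y)$, we obtain
$$F(t/2)\le h_t(\x,\y)\exp\Big(2K\int_0^{t/2}\cG_{A\tau}V(\m)\,ds\Big).$$
Exchanging $\x$ and $\y$ gives the same bound, with $\int_{t/2}^t$ in place of $\int_0^{t/2}$, for $\int\kV_{t/2}(\cdot,\y)^2\rho^{-2}\,dw$, where $\rho$ is taken at $s=t/2$. The semigroup identity and the Cauchy--Schwarz inequality finish the proof.
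\end{proof}

\subsection{Proof of Theorem \ref{teo:signed}}
If $V$ is Green bounded and strongly subcritical, then \eqref{eq:Jensen}, Proposition \ref{prop:upper}, and Lemma \ref{lem:tube} give
$$\Big|\log\frac{\kV_t(\x,\y)}{h_t(\x,\y)}\Big|\le K'\min\Big\{\Dr,\ \Gr\log\big(2+d(\x,\y)^2/t\big)\Big\}$$
for some $K'$. This proves (a)$\implies$(c), and it gives $\kV_t\asymp h_t$ when $\Dr<\infty$. The implication (c)$\implies$(b), with $c=2$, follows from Corollary \ref{coro:slow}(a). Clearly $\kV_t\asymp h_t$ also implies (b).

Assume (b), with $V$ Green bounded. The kernels for $V_n=\max(V,-n)$ are all bounded by $Ch_{ct}$. By Lemma \ref{lem:Schur}, $\int|V|\psi^2\,dw\le C'(\cE(\psi)+\int V_n\psi^2\,dw)$ for $\psi\in C_c^\infty(\RN)$, with $C'$ independent of $n$. Letting $n\to\infty$, we conclude that
$$\cE(\psi)\le\cE(\psi)+\int V\psi^2\,dw+\int|V|\psi^2\,dw\le(1+C')\Big(\cE(\psi)+\int V\psi^2\,dw\Big).$$
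This is (a), so (i) and (ii) are proved.

Finally, let $V\le0$. By \eqref{eq:Jensen}, $Sh_t\le\kV_t$. Under (b), integration in $\y$ gives
$$\int_0^t\int h_s(\x,\z)|V(\z)|\,dw(\z)\,ds\le C,$$
so $V$ is Green bounded by \eqref{eq:Greenh}. If $\kV_t\le Ch_t$, then $S^*\le C$, and Proposition \ref{prop:S} gives $\Dr<\infty$. This proves (iii). \qed

\appendix
\section{Proof of Lemma \ref{lem:variance}}\label{sec:app}

Let $\nu$ be the probability measure $E(\z,\uu)^{-1}e^{\ip\z\eta}\,d\mu_\uu(\eta)$. Then $\nabla\log E(\z,\uu)$ is the mean of $\nu$, and $\Delta\log E(\z,\uu)$ is the trace of its covariance matrix. On the support of $\nu$ we have $\uu^+-\eta\in\operatorname{span}R$ and $\zeta_i(\eta):=\ip{\omega_i}{\uu^+-\eta}\ge0$. It therefore suffices to show that the mean $\bar\zeta$ of each $\zeta=\zeta_i$ satisfies $\bar\zeta^2\le C\operatorname{Var}_\nu\zeta$. We may assume that $\bar\zeta>0$.

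Write $\uu=g\uu^+$. For $\lambda\ge0$,
$$\Psi(\lambda):=\int e^{-\lambda\zeta}\,d\nu=\frac{\phi_g(\z+\lambda\omega_i,\uu^+)}{\phi_g(\z,\uu^+)}.$$
For $A\ge1$ and $g'\in G$ we have $a_{g'}(\z+A\lambda\omega_i,\uu^+)\le Aa_{g'}(\z+\lambda\omega_i,\uu^+)$. So Corollary \ref{coro:slow}(c) gives $\Psi(\lambda)\le CA^{\gamma+|G|}\Psi(A\lambda)$. By Jensen's inequality, $\Psi(1/\bar\zeta)\ge e^{-1}$. Hence
$$c\,A^{-\gamma-|G|}\le\Psi(A/\bar\zeta)\le\nu(\zeta\le\bar\zeta/2)+e^{-A/2}.$$
Fixing $A$ large enough, we get $\nu(\zeta\le\bar\zeta/2)\ge c'>0$. Thus $\operatorname{Var}_\nu\zeta\ge c'\bar\zeta^2/4$. \qed

\end{document}
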